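# A Berry–Esseen theorem for the circular law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate of convergence in the circular law for i.i.d. matrices. If the entries have a finite third moment, the expected $W_1$ distance to the uniform law on the disc has order exactly $n^{-1/2}$. For $0<\delta<1$, it is $O(n^{-\delta/2})$ if and only if the entries have tails $O(t^{-2-\delta})$. If all moments are finite, the order is $n^{-1/2}$ in $W_p$ for every finite $p$. Three moments also give the local circular law on every scale larger than $n^{-1/2}$. No density or symmetry assumption is made.

## 1. Results

Let $\xi$ be a complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Let $X=(x_{ab})$ be an $n\times n$ matrix of independent copies of $\xi/\sqrt n$, and let $\mu_n$ be its empirical spectral measure. The circular law [TV2] says that $\mu_n$ converges to the uniform probability measure $\nu$ on the unit disc $\mathbb D$.

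### Previous results

* **Complex Gaussian entries.** Meckes and Meckes [MM] proved $\mathbb EW_1(\mu_n,\nu)\lesssim n^{-1/4}$, and the rate $(\log n/n)^{1/2p}$ in $W_p$ for $p\ge2$. They noted that $W_1\ge 2/(3\sqrt{3n})$ for any $n$ points. Chafaï, Hardy and Maïda [CHM] obtained $\sqrt{\log n/n}$ in $W_1$. The optimal rate $n^{-1/2}$ is due to Jalowy [J] in $W_1$ and Prod'homme [P] in $W_2$.
* **All moments finite.** Improving on [OW], Jalowy [J] proved $W_p^p\le n^{-1/2+o(1)}$ for $p=1$ and $p\ge2$. He conjectured that the true order of $W_p$ is $n^{-1/2}$ for all $p$.
* **Few moments.** With $2+\delta$ moments, Tao and Vu [TV1] sketched a Kolmogorov rate $n^{-c}$ with an unspecified $c>0$.
* **Local laws.** These hold on scales $n^{-1/2+\epsilon}$ with all moments [BYY, AEK], and with logarithmic losses with $4+\delta$ moments [GNT]. With all moments, [CEK] proves hyperuniformity on scales $n^{-1/2+\epsilon}$.

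### New results

In Theorems 1, 3 and 4 and the Corollary, we assume that **$\xi$ is real or $\mathbb E\xi^2=0$**. Constants may depend on the law of $\xi$. Put
$$\varepsilon=\varepsilon_n=n^{-1/2}+\mathbb E\big[|\xi|^2\min(1,|\xi|/\sqrt n)\big].$$
This tends to zero for every $\xi$.

**Theorem 1.** $\mathbb EW_1(\mu_n,\nu)\le C\varepsilon_n$.

**Theorem 2.** $\mathbb EW_1(\mu_n,\nu)\ge c\,\big(n^{-1/2}+n\,\mathbb P(|\xi|\ge10\sqrt n)\big)$.

Together they give an analogue of the Berry–Esseen theorem and of Ibragimov's converse to it [I].

**Corollary.** If $\mathbb E|\xi|^3<\infty$, then $\mathbb EW_1\asymp n^{-1/2}$. Conversely, this rate forces $\mathbb P(|\xi|>t)=O(t^{-3})$. For $0<\delta<1$,
$$\mathbb EW_1(\mu_n,\nu)=O(n^{-\delta/2})\iff \mathbb P(|\xi|>t)=O(t^{-2-\delta}).$$

**Theorem 3.** If all moments of $\xi$ are finite, then $\mathbb EW_p(\mu_n,\nu)^p\le C_p\,n^{-p/2}$ for every $1\le p<\infty$.

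**Theorem 4.** Fix $\theta>0$. For every disc $\mathcal B\subset(1-\theta)\mathbb D$ of radius $t\ge\varepsilon_n$,
$$\mathbb E\left|\frac{\mu_n(\mathcal B)}{\nu(\mathcal B)}-1\right|\le C_\theta\frac{\varepsilon_n}{t}.$$

Two gaps remain. For tails of exact order $t^{-3}$, Theorems 1 and 2 differ by a logarithm. For general $\mathbb E\xi^2$, we obtain Theorems 1 and 4 only with $\varepsilon_n+n^{-1/3}$ in place of $\varepsilon_n$ (Remark 12).

### Method

As in [AST, J], we bound transport by the gradient of the potential
$$U(z)=2\int\log|z-w|\,d(\mu_n-\nu)(w),\qquad \Delta U=4\pi(\mu_n-\nu).$$
We estimate $\nabla U$ directly, by one Stein-type integration by parts in Girko's Hermitization. Two deterministic inequalities, (5) and (6), control the error terms. This requires only the order of magnitude of the resolvent, which we obtain from a recursion in the size of the matrix.

Integration by parts for resolvents goes back to [KKP]; see also [GNT, BH]. The unusually small fluctuations of the off-diagonal resolvent block were shown, up to factors $n^\epsilon$, in [CEHS]. Our use of monotonicity in $\eta$ follows [CMS]. The second moment of the determinant is also used in [BCG, HS].

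## 2. Preliminaries

Throughout, $n$ is large; for bounded $n$ the theorems are trivial. We write $\partial,\bar\partial$ for the Wirtinger derivatives in $z$, and $\|\cdot\|_k$ for the $L^k(\mathbb P)$ norm. Let $\chi_t$ be the dilation of a fixed smooth radial probability density, supported in $B(0,t)$.

### Resolvents

For a possibly rectangular matrix $Y$ and $\eta>0$, set
$$P=\eta(YY^*+\eta^2)^{-1},\quad Q=\eta(Y^*Y+\eta^2)^{-1},\quad R=Y^*(YY^*+\eta^2)^{-1}.$$
Then $0\le P,Q\le1/\eta$, and
$$YR=I-\eta P,\quad PY=YQ=\eta R^*,\quad R^*R=P/\eta-P^2,\quad dP=-P\,dY\,R-R^*dY^*P.\tag{1}$$
Let $y$ be column $b$ of $Y$, and let $\hat P$ correspond to $Y$ with that column deleted. Then
$$Q_{bb}=\frac1{\eta+y^*\hat Py},\qquad P=\hat P-\frac{\hat Pyy^*\hat P}{\eta+y^*\hat Py},\qquad 0\le\eta\operatorname{tr}(\hat P-P)\le1.\tag{2}$$
The same holds for rows, with $P$ and $Q$ exchanged.

For $Y=X-z$ define
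$$v=\tfrac1n\operatorname{tr}P,\quad u=\tfrac1n\operatorname{tr}R,\quad \rho=\tfrac1n\operatorname{tr}PQ\ge0,\quad L_\eta=\tfrac1n\log\det(YY^*+\eta^2),$$
$$V=v+\eta,\qquad M=n\eta,\qquad N=Mv=\eta\operatorname{tr}P.$$
By (2), changing one entry, or deleting one row and one column, changes $N$ by at most $1$. For $t\ge1$,
$$P(\eta)\le tP(t\eta),\qquad N(t\eta)\le t^2N(\eta).\tag{3}$$
Differentiation gives
$$\bar\partial L_\eta=-\bar u,\qquad \partial\bar u=-\rho,\qquad \partial_\eta L_\eta=2v.\tag{4}$$
On $\mathbb D$ we have $U=L_0-|z|^2+1$.

Write $\eta\operatorname{tr}P^2R^*=\operatorname{tr}(P^{3/2}YQ^{1/2}\cdot Q^{1/2}P^{1/2})$. The two factors have squared Hilbert–Schmidt norms at most $nv/\eta$ and $n\rho$. Hence
$$|\operatorname{tr}P^2R^*|\le n\,\eta^{-3/2}\sqrt{v\rho}.\tag{5}$$
Let primes denote evaluation at $z'$. Inserting $Y'^*-Y^*=\bar z-\bar z'$ and using (1) gives $(\bar z-\bar z')R'^*P=(I-\eta P')P-\eta R'^*R$. Hence, in trace norm,
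$$\|R'^*P\|_{\rm tr}\le \frac{n\,(v+\sqrt{vv'})}{|z-z'|}.\tag{6}$$

### A small-ball bound

**Lemma 5.** Let $x$ be a vector of independent copies of $\xi/\sqrt n$. For any deterministic vector $w$ and nonzero matrix $H\ge0$,
$$\mathbb P\big((x-w)^*H(x-w)\le c\operatorname{tr}H/n\big)\le\exp(-c\operatorname{tr}H/\|H\|).$$

*Proof.* Assume $\|H\|=1$ and put $T=\operatorname{tr}H\ge1$. Let $x'$ be an independent copy of $x$, and let $Z=\sqrt n\,\|H^{1/2}(x-x')\|$. The square of our probability is at most $\mathbb P(Z^2\le4cT)$.

Write $\sqrt n(x_j-x_j')=\sigma_jd_j$ with independent uniform signs $\sigma_j$. Fix $K$ with $\mathbb P(1/K\le|d_j|\le K)>0$, and let $I$ be the set of indices where this event occurs. By Chernoff's bound, $\sum_{j\in I}H_{jj}\ge c_1T$ except with probability $e^{-c_1T}$.

On this event, condition on everything except $(\sigma_j)_{j\in I}$. Then $Z$ is a convex $K$-Lipschitz function of these signs, with $\mathbb EZ^2\ge c_1T/K^2$. The probability that $Z^2\le\frac14\mathbb EZ^2$ is at most $Ce^{-c_2T}$ by Talagrand's inequality. It is also at most $1-c_2$ by the Kahane–Khintchine and Paley–Zygmund inequalities. So it is at most $e^{-c_3T}$. Since $T\ge1$, the lemma follows. ∎

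### Two regimes

In Sections 3 and 4, fix $z_0\in\mathbb D$ and put $\kappa=1-|z_0|$. We treat two regimes together.

* **(I)** $\xi$ has finite variance, $\kappa\ge\sqrt\varepsilon$, $r=\varepsilon\kappa^{-3/4}$ and $\eta=r^2$. Here $M\ge\kappa^{-3/2}$.
* **(II)** $\xi$ has all moments, $\kappa\ge n^{-1/10}$, $r=n^{-1/2}$ and $\eta=r^2\kappa^{-1/2}$. Here $M=\kappa^{-1/2}$.

In both, $n^{-1/2}\le r=o(\kappa)$. The point $z$ ranges over $B=B(z_0,100r)$, where $\kappa/2\le1-|z|\le2\kappa$.

We write $Z\preceq Z'$ if $|Z|\le\Theta Z'$ for a random variable $\Theta$ with $\|\Theta\|_k\le C_k$ for every $k$ and all $n\ge n_0(k)$. The variable $\Theta$ may depend on $z_0$, $z$ and matrix indices, but $C_k$ and $n_0$ may not. This relation is stable under products. It is also stable under averaging over parameters on which $Z'$ does not depend. It hides no power of $n$.

## 3. A priori bounds

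### Adding a row and a column

Temporarily let $Y$ be an $m\times m$ matrix of independent copies of $\xi/\sqrt n$, minus $z$. We keep the normalization $v=\frac1n\operatorname{tr}P$. Write the matrix of the next size as $Y_+=\begin{pmatrix}Y&x\\y^*&x_0-z\end{pmatrix}$, and put
$$\alpha=\eta+x^*Px,\quad\beta=\eta+y^*Qy,\quad\gamma=x_0-y^*Rx,\quad D=\alpha\beta+|z-\gamma|^2.$$
We have $\begin{pmatrix}-i\eta&Y\\Y^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}iP&R^*\\R&iQ\end{pmatrix}$. The Schur complement formula therefore shows that the last diagonal entry of $P_+$ is $\alpha/D$, and that $\det(Y_+Y_+^*+\eta^2)=D\det(YY^*+\eta^2)$.

Take the logarithmic derivative in $\eta$ and use $|\partial_\eta(\alpha\beta)|\le2\alpha\beta/\eta$. This gives
$$\left|\frac{V_+}V-1-\frac{\operatorname{Re}(\overline{(\gamma-z)}\gamma_1)}D\right|\le\frac{\alpha\beta}{MVD},\qquad \gamma_1:=\frac{\partial_\eta\gamma}{nV}=\frac{2y^*RPx}{nV}.\tag{7}$$
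Set
$$A=\alpha/V,\qquad \mathfrak m=\min(1,\alpha\beta),\qquad\Gamma=\frac{\alpha\beta}{MV}+|\gamma|^2+|\gamma_1|^2.$$
Given $Y$, the variables $\alpha$ and $\beta$ are independent with mean $V$. Given $Y$ and $x$, the variables $\gamma$ and $\gamma_1$ are centered. From $R^*R\le P/\eta$ and $\|P\|\le nV$,
$$\mathbb E[\Gamma\mid Y,x]\le6AV/M.\tag{8}$$

Fix $z_*>0$ and an integer $j$. Suppose $|z|\ge z_*$ and $\Gamma\le c_*$, where $c_*=c_*(z_*)$ is small. Then $V_+\asymp V$, and Taylor expansion in (7) gives
$$\begin{aligned}(V_+/V)^j&=1+\Lambda'+O(\Gamma+\mathfrak m\sqrt\Gamma),\\ D^{-1}(V_+/V)^j&=(|z|^2+\alpha\beta)^{-1}+\Lambda+O(\Gamma+\mathfrak m\sqrt\Gamma).\end{aligned}\tag{9}$$
Here $\Lambda,\Lambda'$ are real-linear in $(\gamma,\gamma_1)$ with bounded deterministic coefficients. In particular they are centered given $Y,x$.

**Lemma 6.** For $Y=X-z$, uniformly in $\eta'\in[\eta,1]$, we have $\eta'\preceq v(\eta')$ and $1/v(\eta')\preceq\kappa^{-1/2}$.

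*Proof.* Write $\eta$ for $\eta'$; the values in (I) and (II) are used only as lower bounds. Let $y_b$ be the columns of $Y$. Then $Q_{bb}\ge\eta/(1+\|y_b\|^2)$. By the AM–GM inequality and independence, for $k\le n$,
$$\mathbb E(\eta/v)^k\le\prod_b\mathbb E(1+\|y_b\|^2)^{k/n}\le3^k.$$
It remains to prove $1/V\preceq\kappa^{-1/2}$. We claim that for $k\ge2$ and every size $m$,
$$\mathbb E\big[\tfrac\alpha D V_+^{-k-1}\mid Y\big]\ge(1+\kappa/2)V^{-k}-C\kappa^{1-k/2}.\tag{10}$$
For $m\ge n$, exchangeability of the diagonal entries of $P_+$ gives $\mathbb EV_+^{-k}\ge\mathbb E\frac\alpha DV_+^{-k-1}$. So (10) implies that $e_m=\mathbb EV_m^{-k}-2C\kappa^{-k/2}$ satisfies $e_{m+1}\ge(1+\kappa/2)e_m$. Since $e_m\le\eta^{-k}$ for all $m$, we must have $e_n\le0$, as required.

We now prove (10), conditioning on $Y$ throughout.

*Small $z$.* By Lemma 5, $A\ge c$ with probability at least $c$. If $N\ge1/2$, then $V_+\le3V$. If $N<1/2$, then $R^*R\ge P/(2\eta)$, so given $x$ the linear form $\gamma$ has variance at least $\alpha/(2M)$. In that case Lemma 5, with $H$ of rank one, gives $D\ge c\alpha/M$ with conditional probability at least $c$.

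By Markov's inequality we may also require $\Gamma\le CV/M$ and $\alpha\beta\le CV^2$. By (7), $V_+/V\le1+\Gamma/D+\sqrt{\Gamma/D}$. So in both cases, with probability bounded below,
$$A\ge c,\qquad V_+\le CV,\qquad D\le C(|z|^2+V+V^2).$$
Thus there is $z_*=z_*(k)>0$ such that the left side of (10) is at least $2V^{-k}$ when $|z|\le z_*$ and $V\le z_*$. When $V>z_*$, the right side of (10) is negative for large $C$.

*The case $|z|\ge z_*$.* By (9),
$$D^{-1}(V_+/V)^{-k-1}\ge|z|^{-2}+\Lambda-C(\Gamma+\mathfrak m).\tag{11}$$
This also holds when $\Gamma>c_*$, since for large $C$ the right side is then negative. Put $t=V/\sqrt\kappa$. We will show
$$\mathbb E\big[AD^{-1}(V_+/V)^{-k-1}\big]\ge|z|^{-2}-o(\kappa)-C\kappa(\sqrt t+t^2).\tag{12}$$
This implies (10), because $|z|^{-2}\ge1+\kappa$ and $C(\sqrt t+t^2)\le\frac14+C't^k$.

In regime (II), $\mathbb EA^2\lesssim1$. By (8), $\mathbb EA(\Gamma+\mathfrak m)\lesssim V/M+V^2\le\kappa(t+t^2)$, which proves (12).

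In regime (I), the left side of (11) is nonnegative, so it is at least $|z|^{-2}-C\min(1,\sqrt\Gamma+\alpha\beta)$. By (8) and Jensen's inequality, the loss in (12) is at most $C\,\mathbb E\varphi(\sqrt A)$, where
$$\varphi(s)=s^2\min(1,ds+V^2s^2),\qquad d=\sqrt{V/M}.$$
We have $\sqrt A\le1+\|\sum_j\xi_jw_j\|$, where $\xi_j=\sqrt n\,x_j$ and $w_j=P^{1/2}e_j/\sqrt{nV}$. These vectors satisfy $\sum\|w_j\|^2\le1$ and $\|w_j\|^2\le1/(MV)$.

Split $\xi_j$ into its centered truncations below and above $1/d$, and let $S'$ and $S''$ be the corresponding sums. Put $\ell=\mathbb E|\xi|^2\min(1,d|\xi|)$. Rosenthal's inequality in Hilbert space gives
$$\mathbb E\|S''\|^2\le\ell,\qquad \mathbb E\|S'\|^3\lesssim1+\ell/d,\qquad\mathbb E\|S'\|^4\lesssim1+\frac{\ell}{d^2MV}=1+\frac\ell{V^2}.$$
Since $\varphi$ is increasing and $\varphi(2s)\le16\varphi(s)$,
$$\mathbb E\varphi(\sqrt A)\lesssim\ell+d+V^2\lesssim\varepsilon+\varepsilon d\sqrt n+V^2\le\varepsilon+\kappa\sqrt t+\kappa t^2.$$
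As $\varepsilon=o(\kappa)$, this proves (12). ∎

Return to $Y=X-z$. For any $a,b$, define three quantities that do not depend on $x_{ab}$:

* $p_{ab}$ is the entry $P_{aa}$ computed with column $b$ deleted;
* $q_{ab}$ is the entry $Q_{bb}$ computed with row $a$ deleted;
* $V_*$ is the infimum of $V$ over all values $x_{ab}\in\mathbb C$.

By (2), $P_{aa}\le p_{ab}$ and $Q_{bb}\le q_{ab}$.

**Lemma 7.** We have $p_{ab},q_{ab}\preceq1/V\preceq\kappa^{-1/2}$. Moreover $V\preceq1$, $1/(MV_*)\preceq1$ and $V/V_*\preceq1$.

*Proof.* By Lemma 6 and $M\ge\kappa^{-1/2}$,
$$1/N(t\eta)\preceq1/t\qquad(1\le t\le1/\eta).\tag{13}$$
By (2), $1/p_{ab}=\eta+yQ^\circ y^*$. Here $Q^\circ$ belongs to the minor without row $a$ and column $b$, and $y$ is row $a$ without its $b$th entry. Since $|\eta\operatorname{tr}Q^\circ-N|\le1$, Lemma 5 gives, at every value of the parameter $\eta$,
$$\mathbb P(p_{ab}v>C_0,\ N\ge s)\le Ce^{-cs}.\tag{14}$$
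Take $C_0\ge1$. By (3), (13) and (14), for $1\le t\le1/\eta$ and every $j$,
$$\mathbb P\big((p_{ab}v)(\eta)>C_0t^2\big)\le\mathbb P\big((p_{ab}v)(t\eta)>C_0\big)\le Ce^{-c\sqrt t}+\mathbb P(N(t\eta)<\sqrt t)\le C_jt^{-j}.$$
For $t>1/\eta$ the second event is empty. Thus $p_{ab}v\preceq1$, and likewise $q_{ab}v\preceq1$. Lemma 6 gives $V\preceq v$. Also $v^2\le\frac1n\sum_ap_{a1}v\preceq1$.

If $N(t\eta)\ge2$, then $N(t\eta)\ge1$ for every value of $x_{ab}$, so $MV_*\ge t^{-2}$ by (3). For $t>1/\eta$ this bound is automatic, as $MV_*\ge\eta^2$. Hence (13) gives $1/(MV_*)\preceq1$. Finally $V\le V_*+1/M$. ∎

The next lemma is needed only for Theorem 3.

**Lemma 8.** In regime (II), $V\preceq\sqrt\kappa$, and $p_{ab},q_{ab}\preceq\sqrt\kappa$ for $a\ne b$.

*Proof.* By Lemma 7 we may assume $\kappa\le1/4$, so that $|z|\ge1/2$. Use the notation of (7) with $m=n-1$, so that $Y_+=X-z$. Let $k\ge2$. By exchangeability,
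$$0=\mathbb E\big[(\alpha/D+\eta-V_+)V_+^{k-1}\big].$$
We have $V\le V_++\sqrt\kappa\preceq1$ and $\alpha/D\preceq\kappa^{-1/2}$. Since $\xi$ has all moments, $A\preceq1$ and $\Gamma\preceq V/M\preceq\sqrt\kappa$. So $\mathbb P(\Gamma>c_*)$ is smaller than any fixed power of $\kappa$, up to a constant. We may therefore insert (9) at a cost $O(\kappa^k)$.

Use $(|z|^2+\alpha\beta)^{-1}\le1+C\kappa-\mathfrak m/2$ and $\eta\le\kappa^{3/2}$. The linear terms have mean zero, so
$$\mathbb E[V^kA\mathfrak m]\lesssim\mathbb E\big[V^k\big(\kappa+\kappa^{3/2}/V+(1+A)(\Gamma+\mathfrak m\sqrt\Gamma)\big)\big]+\kappa^k.$$
Given $Y$, Lemma 5 shows $\mathbb EA\mathfrak m\gtrsim\min(1,V^2)$, while $\mathbb E(1+A)\mathfrak m\lesssim\min(1,V^2)$. Use $\mathfrak m\sqrt\Gamma\le\theta\mathfrak m+\Gamma/\theta$ with a small constant $\theta$, and (8). We get
$$\mathbb E[V^k\min(1,V^2)]\lesssim\mathbb E\big[V^k(\kappa+\kappa^{3/2}/V+\sqrt\kappa\,V)\big]+\kappa^k.$$
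For a large constant $K$, the range $K\sqrt\kappa\le V\le1/(K\sqrt\kappa)$ is absorbed into the left side. Smaller $V$ contribute $O(\kappa^{k/2+1})$. Larger $V$ contribute $O(\kappa^k)$, since $V\preceq1$. As $V^k\le\kappa^{k/2}+\kappa^{-1}V^k\min(1,V^2)$, we obtain $V\preceq\sqrt\kappa$. Hence $V_+\le V+1/M\preceq\sqrt\kappa$.

For $a\ne b$, replace column $b$ of $X-z$ by zero and apply the Schur formula at index $a$. This gives $p_{ab}=\alpha/D$, with $\alpha\preceq\sqrt\kappa$ by (2) and the first part, and with $|\gamma|^2\preceq\alpha/M\preceq\kappa$. If $|\gamma|\le1/4$, then $D\ge1/16$. Therefore $p_{ab}\le16\alpha+16|\gamma|^2p_{ab}\preceq\sqrt\kappa$. Transposition gives the bound for $q_{ab}$. ∎

### Removing the regularization

Let $\sigma$ be the least singular value of $X-z$, where $|z|\le1$. We use two known bounds, both valid under finite variance:

* [JS, Theorem 1.1]: $\mathbb P(\sigma\le t/n)\le C(t+e^{-ct^2n})$ for $0\le t<1$.
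* [TV1, Theorem 2.1]: for each $j$ there is $K$ with $\mathbb P(\sigma\le n^{-K})\le Cn^{-j}$.

**Lemma 9.** Let $\mathcal L=r^{-2}\int_B(L_\eta-L_0)\ge0$. In regime (I), $\mathbb E\mathcal L\lesssim r^2$. In regime (II), $\mathcal L\preceq r^2\log(2/\kappa)$.

*Proof.* We have $L_\eta\le\log(1+\|Y\|_{\rm HS}^2/n)$ and $-L_0\le2\int\log_+|z-w|^{-1}d\mu_n(w)$. Thus $\mathbb E\int_{\mathbb D}(L_\eta-L_0)^k\le C_k$ for each $k$. By Cauchy–Schwarz and [TV1], we may discard the event $\sigma\le n^{-K}$, with $K$ depending on the moment being estimated.

By [JS], $\mathbb P(n\sigma\le t)\lesssim t+n^{-1/3}$. So $\mathbf 1_{\sigma>n^{-K}}\log_+(1/n\sigma)\preceq1$. Apply $\log(1+s)\le\frac s{1+s}(1+\log(1+s))$ to each singular value. On the retained event, for $\eta_0\le\eta$,
$$L_{\eta_0}-L_0\le\eta_0v(\eta_0)\big(1+\log(1+\eta_0^2/\sigma^2)\big)\preceq\eta_0v(\eta_0)\log(2M).\tag{15}$$
In regime (II), take $\eta_0=\eta$ and use Lemma 8.

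In regime (I), take $\eta_0=\eta/\sqrt M$ and let $\eta'\in[\eta_0,\eta]$. By (3) and Lemma 7, $(p_{a1}v)(\eta')\preceq M$. If $v(\eta')\ge1$, then $N(\eta')\ge\sqrt M$. Hence (14) and $v^2\le\frac1n\sum_ap_{a1}v$ give
$$\mathbb Ev(\eta')^2\le1+C_0+CMe^{-c\sqrt M}\lesssim1.$$
By (4) and (15), $\mathbb E\mathcal L\lesssim\eta+\eta_0\log(2M)\lesssim r^2$. ∎

## 4. The gradient of the potential

From now on, $k=1$ in regime (I), and $k\ge1$ is any fixed integer in regime (II).

A *test function* is a smooth $g$ supported in $B$ with $|\nabla^jg|\le C_jr^{-j}$ for all $j\ge0$. If $\mathbb E\xi^2=0$, every test function is called *admissible*. If $\xi$ is real, admissibility also requires $|g|\lesssim|\operatorname{Im}z|/r$. Put
$$F(g)=r^{-2}\int g\,(\bar u+z),\qquad J_g=r^{-2}\int|g|^2\rho.$$
For fixed $n$, both are bounded random variables.

**Lemma 10.** For admissible $g$, $\ \|F(g)\|_k\lesssim r\,(1+\|J_g\|_k^{1/2})$.

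*Proof.* Write $F=F(g)$, $\langle F\rangle=(|F|^2+r^2)^{1/2}$ and $\Phi=\bar F\langle F\rangle^{k-2}$. By (4),
$$F=r^{-2}\int(\bar\partial g)\,L_\eta+\text{constant}.\tag{16}$$

*Step 1: integration by parts.* Fix $z\in B$ and put $f_{ab}=P_{ba}\Phi/V$. Regard $f_{ab}$ as a function of a complex variable $x_{ab}$, with Wirtinger derivatives $\partial_{ab},\bar\partial_{ab}$. With $\tau=\mathbb E\xi^2$, define
$$\mathcal E_{ab}=\mathbb E[x_{ab}f_{ab}]-\tfrac1n\mathbb E[(\bar\partial_{ab}+\tau\partial_{ab})f_{ab}].$$
By (1),
$$\tfrac1n\operatorname{tr}PX=zv+\eta\bar u,\qquad\bar\partial_{ab}P_{ba}=-(R^*)_{bb}P_{aa},\qquad\bar\partial_{ab}V=-\tfrac1n(PR^*)_{ab}.$$
Summing over $a,b$ gives the exact identity
$$\mathbb E[(\bar u+z)\Phi]=\mathbb E[T_1+T_2+T_3+\tau T_4]+\frac1n\sum_{a,b}\mathcal E_{ab},\tag{17}$$
where
$$T_1=\frac{z\eta}V\Phi,\quad T_2=\frac{\operatorname{tr}P^2R^*}{n^3V^2}\Phi,\quad T_3=\frac1{n^2V}\sum_{a,b}P_{ba}\bar\partial_{ab}\Phi,\quad T_4=\frac1{n^2}\sum_{a,b}\partial_{ab}f_{ab}.$$

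*Step 2: the explicit terms.* We have $\eta/V\preceq\eta\kappa^{-1/2}\le r$, so $T_1\preceq r\langle F\rangle^{k-1}$. By (5) and Lemma 7,
$$|T_2|\le\sqrt{\rho/n}\,(MV)^{-3/2}|\Phi|\preceq r\sqrt\rho\,\langle F\rangle^{k-1}.$$
By (16), $\bar\partial_{ab}\Phi=\frac1n\int_B\mathcal K(z')(R'^*)_{ab}\,d^2z'$. The random kernel $\mathcal K$ does not depend on $a,b$, and $|\mathcal K|\lesssim r^{-4}\langle F\rangle^{k-1}$. Thus (6) gives
$$|T_3|\lesssim\frac{\langle F\rangle^{k-1}}{n^2r^4}\int_B\frac{1+\sqrt{V'/V}}{|z-z'|}\,d^2z'\preceq\frac{\langle F\rangle^{k-1}}{nr}\le r\langle F\rangle^{k-1}.$$
Here we used $\sqrt{V'/V}\preceq nr^2$, which follows from Lemma 7 in (I) and from Lemmas 7 and 8 in (II).

The term $T_4$ matters only for real $X$. In that case $R(z)^T=R(\bar z)^*$ and $P(z)^T=P(\bar z)$. The part of $T_4$ in which $\Phi$ is differentiated is bounded like $T_3$, with $\bar z'$ in place of $z'$. The other two parts are
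$$-\frac{\operatorname{tr}(PR(\bar z)^*)}{n^2V}\Phi+\frac{\operatorname{tr}(PP(\bar z)R(\bar z)^*)}{n^3V^2}\Phi.$$
By (6), their modulus is at most $(1+1/MV)|\Phi|/(n|\operatorname{Im}z|)$. Admissibility therefore gives $gT_4\preceq r\langle F\rangle^{k-1}$.

*Step 3: derivatives in one entry.* Fix $a,b$ and put
$$s=\sqrt{p_{ab}q_{ab}},\qquad S^2=r^{-2}\int_Bs(z')^2\,d^2z',\qquad\omega=\sqrt{p_{ab}p_{bb}}/V.$$
By Lemma 7, $s,S\preceq\kappa^{-1/2}$ and $\omega\preceq\kappa^{-1}$.

In the notation of (2), consider the vector $\zeta=(\sqrt\eta,\hat P^{1/2}y)$. It is affine in $x=x_{ab}$ with speed $\sqrt{p_{ab}}$, and $|\zeta|^2=1/Q_{bb}\ge1/q_{ab}$. So the $j$th derivatives in $x$ of $e=\hat P^{1/2}y/|\zeta|$ and of $\log|\zeta|$ are $O(s^j)$ for $j=1,2$. Moreover,
$$P=\hat P^{1/2}(I-ee^*)\hat P^{1/2},\qquad nL_\eta=\log|\zeta|^2+\text{a term independent of }x.$$
Uniformly in $x\in\mathbb C$, we get $|P_{ba}|\le\sqrt{p_{ab}p_{bb}}$ and, for $j=1,2$,
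$$|\nabla_x^jP_{ba}|\lesssim\sqrt{p_{ab}p_{bb}}\,s^j,\qquad|\nabla_x^jV|\lesssim s^j/M,\qquad|\nabla_x^jF|\lesssim S^j/(nr).$$
The bounds on $V_*$ in Lemma 7 and the chain rule now give
$$\sup_x|\nabla_x^j(P_{ba}/V)|\preceq\omega s^j\quad(j=0,1,2),\qquad|\nabla_x^j\Phi|\lesssim\frac{S^j}{nr^2}\langle F(x)\rangle^{k-1}\quad(j=1,2).\tag{18}$$

*Step 4: the remainder in regime (I).* Let $H_{ab}=\sup_x(|\nabla_xf_{ab}|+|\nabla_x^2f_{ab}|)$, which is independent of $x_{ab}$. Taylor expansion at $x=0$ gives
$$|\mathcal E_{ab}|\lesssim\mathbb EH_{ab}\cdot\mathbb E\big[\min(|x_{ab}|^2,|x_{ab}|^3)+|x_{ab}|/n\big]\lesssim\frac\varepsilon n\,\mathbb EH_{ab}.$$
Since $nr^2=M\ge\kappa^{-3/2}$, (18) yields $H_{ab}\preceq\kappa^{-1/2}+\omega s+\omega s^2$. By Lemma 7, $\omega s\preceq\kappa^{-1/2}p_{ab}/V$ and $\omega s^2\preceq p_{ab}q_{ab}/V^2$. Thus $H_{ab}\le\Theta_{ab}\,\kappa^{-1/2}w_{ab}$, where $\Theta_{ab}\preceq1$ and
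$$w_{ab}=1+\frac{p_{ab}}V+\frac{p_{ab}Q_{bb}}{V^2}+\kappa^{-3/2}(q_{ab}-Q_{bb})\preceq\kappa^{-2}.$$
By (2), $\frac1n\sum_ap_{ab}\le v+1/M$ and $\frac1n\sum_b(q_{ab}-Q_{bb})\le1/M$. Therefore $n^{-2}\sum w_{ab}\le4+2/(MV)\preceq1$.

Splitting according to whether $\Theta_{ab}\le\kappa^{-1/4}$ gives $\mathbb E\Theta_{ab}w_{ab}\le\kappa^{-1/4}\mathbb Ew_{ab}+C$. Hence
$$\frac1n\sum_{a,b}|\mathcal E_{ab}|\lesssim\varepsilon\kappa^{-3/4}=r.$$

*Step 5: the remainder in regime (II).* Here $\sqrt n\,x_{ab}\preceq1$. On the segment $[0,x_{ab}]$ we have $\langle F(x)\rangle\le\langle F\rangle+CrS|x_{ab}|\preceq\langle F\rangle$. By (18), the supremum of $|\nabla_x^2f_{ab}|$ on this segment is $\preceq\omega(s+S)^2\langle F\rangle^{k-1}$.

For $a\ne b$, Lemma 8 gives $\omega(s+S)^2\preceq1$. For $a=b$ this quantity is $\preceq\kappa^{-2}\le n$. The Taylor remainder carries the factor $|x_{ab}|^3+|x_{ab}|/n\preceq n^{-3/2}$. By Hölder's inequality,
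$$\frac1n\sum_{a,b}|\mathcal E_{ab}|\lesssim r\,\|\langle F\rangle\|_k^{k-1}.$$

*Step 6: conclusion.* Multiply (17) by $r^{-2}g(z)$ and integrate in $z$. The left side becomes $\mathbb EF\Phi\ge\mathbb E\langle F\rangle^k-r\,\mathbb E\langle F\rangle^{k-1}$. By Cauchy–Schwarz in $z$, the integrated $T_2$ is $\preceq rJ_g^{1/2}\langle F\rangle^{k-1}$. Hölder's inequality gives
$$\|\langle F\rangle\|_k^k\lesssim r\,(1+\|J_g\|_k^{1/2})\,\|\langle F\rangle\|_k^{k-1}.\qquad∎$$

**Proposition 11.** In regime (I),
$$\mathbb E\int_{B(z_0,r)}|\nabla U|\lesssim r^3.$$
In regime (II), $\nabla(U*\chi_r)(z_0)\preceq r\log(2/\kappa)$.

*Proof.* We first control $\rho$. By (4), every test function $\psi$ satisfies
$$F(r\partial\psi)=r^{-1}\int\psi\,(\rho-1).\tag{19}$$
Choose a bump function $0\le\phi\le1$ equal to $1$ on $B(z_0,3r)$, and a function $\psi$, as follows.

* If $\mathbb E\xi^2=0$ or $|\operatorname{Im}z_0|\ge10r$, let $\phi$ be supported in $B(z_0,4r)$, and put $\psi=\phi^4$.
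* Otherwise let $\phi$ be radially nonincreasing about $\operatorname{Re}z_0$, with support of radius $20r$. Put $\psi=\phi^4-2i(\operatorname{Im}z)\partial(\phi^4)$, so that $\partial\psi=-2i(\operatorname{Im}z)\partial^2(\phi^4)$.

In both cases $\operatorname{Re}\psi\ge\phi^4$, the function $r\partial\psi$ is admissible, and $|r\partial\psi|\lesssim\phi^2$. Put $J=r^{-2}\int\phi^4\rho$. Then (19) and Lemma 10 give $\|J\|_k\lesssim1+\|J\|_k^{1/2}$, so $\|J\|_k\lesssim1$.

It follows that $\|F(g)\|_k\lesssim r$ for every test function $g$ supported in $B(z_0,3r)$. In the first case $g$ is admissible. In the second, write
$$g=r\,\partial\big(2i(\operatorname{Im}z)g/r\big)-2i(\operatorname{Im}z)\partial g,$$
and apply (19) to the first term and Lemma 10 to the second.

For such $g$, (4) gives
$$r^{-2}\int g\,\bar\partial U=-F(g)+r^{-2}\int(\bar\partial g)(L_\eta-L_0).\tag{20}$$
By Lemma 9, the $L^k$ norm of (20) is $O(r)$ in (I) and $O(r\log(2/\kappa))$ in (II). Take $g=r^2\chi_r(z-\cdot)$. This proves the claim in (II). In (I) it gives $\mathbb E|\nabla(U*\chi_r)(z)|\lesssim r$ on $B(z_0,r)$.

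Next take $g=r\partial\psi$, where $\psi\ge0$ equals $1$ on $B(z_0,2r)$ and is supported in $B(z_0,3r)$. This gives $\mathbb E\mu_n(B(z_0,2r))\lesssim r^2$. By Newton's theorem for radial charges,
$$|\nabla U(z)-\nabla(U*\chi_r)(z)|\le2\int_{|w-z|<r}\frac{d(\mu_n+\nu)(w)}{|z-w|}.$$
The integral of the right side over $B(z_0,r)$ has expectation $O(r^3)$. ∎

**Remark 12.** The assumption on $\mathbb E\xi^2$ was used only for $T_4$. For arbitrary $\tau$, the bound $\|P\|_{\rm HS}^2,\|R\|_{\rm HS}^2\le nv/\eta$ gives $T_4\preceq1/M$ in regime (I). This is at most $r$ once $\varepsilon$ is replaced by $\varepsilon+n^{-1/3}$. The rest of the proof is unchanged.

## 5. Proofs of the upper bounds

For compactly supported Lipschitz $f$,
$$\int f\,d(\mu_n-\nu)=-\frac1{4\pi}\int\nabla f\cdot\nabla U.\tag{21}$$

### Proof of Theorem 4

Bound $\mathbf 1_{\mathcal B}$ above and below by $(1/\varepsilon)$-Lipschitz functions that agree with it outside the $\varepsilon$-neighbourhood of $\partial\mathcal B$. This neighbourhood is covered by $O(t/\varepsilon)$ discs of radius $\varepsilon$. Here $r\asymp\varepsilon$, so (21) and Proposition 11 give $\mathbb E|\mu_n(\mathcal B)-\nu(\mathcal B)|\lesssim\varepsilon t$. Finally $\nu(\mathcal B)=t^2$. ∎

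### Proof of Theorem 1

Put $h=\sqrt\varepsilon\ge n^{-1/4}$.

*The interior.* Cover $\{|z|\le1-h\}$ with bounded overlap by discs from regime (I). For $I_1=\int_{|z|\le1-h}|\nabla U|$, Proposition 11 gives
$$\mathbb EI_1\lesssim\varepsilon\int_{\mathbb D}(1-|z|)^{-3/4}\lesssim\varepsilon.$$

*The edge and the exterior.* Distinct monomials in the determinant are orthogonal in $L^2$. Hence
$$\mathbb E|\det(X-z)|^2=\sum_{j=0}^n\frac{n!}{(n-j)!\,n^j}|z|^{2(n-j)}.$$
This is at most $n!\,n^{-n}e^{n|z|^2}$, and also at most $\sum_j|z|^{2(n-j)}$. Since $U=L_0-\log|z|^2$ outside $\mathbb D$, we get
$$\mathbb Ee^{nU(z)}\le3n\ \text{ for all }z,\qquad\mathbb Ee^{nU(z)}\le2\ \text{ for }|z|=3/2.\tag{22}$$
In particular $\mathbb EU_+(z)\lesssim(\log n)/n$.

For $1/2\le t\le1$, the mean of $U$ on the circle $|z|=t$ is at least $2\log t+1-t^2\ge-C(1-t)^2$. For $t\ge1$ it equals $2\int\log_+(|w|/t)\,d\mu_n\ge0$. Put $I_2=h^{-1}\int_{1-2h\le|z|\le3}|U|$. Since $|U|=2U_+-U$,
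$$\mathbb EI_2\lesssim h^2+\frac{\log n}{nh}\lesssim\varepsilon.$$
Taking $t=3/2$ and using (22) gives $\mathbb E\mu_n(|w|>2)\lesssim1/n$. Schur's inequality gives $\mathbb E\int|w|^2d\mu_n\le1$. So $I_3=\int_{|w|>2}|w|\,d\mu_n$ satisfies $\mathbb EI_3\lesssim n^{-1/2}$.

*Duality.* Let $f$ be $1$-Lipschitz with $f(0)=0$. At a cost $I_3$, replace it by a $C$-Lipschitz function $f_1$ supported in $|z|\le5/2$ and equal to $f$ on $|z|\le2$. Put $f_2=f_1*\chi_h$. Then $|f_1-f_2|\lesssim h$, $|\nabla f_2|\lesssim1$ and $|\Delta f_2|\lesssim1/h$.

Let $0\le\psi\le1$ equal $1$ on $|z|\le1-2h$ and $0$ on $|z|\ge1-h$, with $|\nabla\psi|\lesssim1/h$. Decompose
$$f_1=\psi(f_1-f_2)+(1-\psi)(f_1-f_2)+f_2,$$
and integrate each term against $\mu_n-\nu$.

* The first term is $C$-Lipschitz and supported in $|z|\le1-h$. It contributes $O(I_1)$.
* The second contributes at most $Ch\int(1-\psi)\,d(\mu_n+\nu)\lesssim h^2+I_1$, by (21) applied to $\psi$.
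* For the third, integrate by parts:
$$\int\nabla f_2\cdot\nabla U=\int\psi\nabla f_2\cdot\nabla U-\int U\operatorname{div}\big((1-\psi)\nabla f_2\big)=O(I_1+I_2).$$

These bounds are uniform in $f$. By Kantorovich duality, $W_1(\mu_n,\nu)\lesssim\varepsilon+I_1+I_2+I_3$. ∎

### Proof of Theorem 3

Near the edge we use two results of [AEK, Theorems 2.1 and 2.3, Remark 2.5]; see also [J, Section 2]. Suppose all moments of $\xi$ are finite, and fix $\epsilon,j>0$. Each of the following holds with probability $1-O(n^{-j})$.

* The spectral radius of $X$ is at most $1+n^{-1/2+\epsilon}$. Call this event $\Omega$.
* For a given $f\in C_c^2(B(0,4))$ with $\|\Delta f\|_{L^3}\le n^C\|\Delta f\|_{L^1}$, we have $|\int f\,d(\mu_n-\nu)|\le n^{-1+\epsilon}\|\Delta f\|_{L^1}$. The probability bound is uniform in $f$.

We may assume $p$ is an integer, $p\ge2$. Put $\epsilon=1/(20p)$, $r=n^{-1/2}$ and $h=n^{-1/10}$. A tilde denotes convolution with $\chi_r$.

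Let $|z|\le2$ and $r\le t\le1/2$. Apply the second result to the components of $\nabla(\log|\cdot|*\chi_t)(z-\cdot)$, cut off outside $B(0,3)$. With probability $1-O(n^{-j})$,
$$|\nabla(U*\chi_t)(z)|\lesssim n^{-1+\epsilon}/t.$$
For $||z|-1|\le h$, use this with $t=r$. For $|z|\ge1+h$, the function $U$ is harmonic in $B(z,h/2)$ on $\Omega$, so we may use $t=h/2$ to bound $\nabla\tilde U(z)$. For $|z|\le1-h$, use Proposition 11. Since $|\nabla\tilde U|\lesssim1/r$ always holds,
$$\mathbb E\int_{|z|\le2}|\nabla\tilde U|^p\lesssim r^p\Big(1+hn^{p\epsilon}+\int_{\mathbb D}\log^p\frac2{1-|z|}\Big)\lesssim r^p.\tag{23}$$

Put $d=3n^{-1/2+\epsilon}$. Define $\nu'$ from $\nu$ by spreading the mass of $\{1-d<|z|<1\}$ uniformly over $\{1-d<|z|<1+d\}$. Its density is bounded below on $B(0,1+d)$, and $W_p(\nu,\nu')^p\lesssim d^{p+1}\lesssim r^p$.

The measure $\tilde\nu-\nu'$ is radial, has bounded density and mass zero, and is supported in $||z|-1|\le d$. It is therefore the divergence of a radial field $\mathbf j_0$ supported there, with $|\mathbf j_0|\lesssim d$. Thus
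$$\tilde\mu_n-\nu'=\operatorname{div}\mathbf j,\qquad\mathbf j=\nabla\tilde U/4\pi+\mathbf j_0.$$
On $\Omega$, both $\tilde\mu_n$ and $\nu'$ live on $B(0,1+d)$. By Poincaré's inequality, Sobolev extension to $B(0,2)$ and Hahn–Banach, there is a field $\mathbf j'$ vanishing outside $B(0,1+d)$, with the same divergence and with $\|\mathbf j'\|_{L^p}\lesssim\|\mathbf j\|_{L^p(B(0,2))}$.

Following [L], apply the Benamou–Brenier inequality to the path $(1-t)^p\nu'+(1-(1-t)^p)\tilde\mu_n$. It gives
$$W_p(\tilde\mu_n,\nu')^p\le p^p\int|\mathbf j'|^p\Big(\frac{d\nu'}{d^2z}\Big)^{1-p}\lesssim\int_{|z|\le2}|\nabla\tilde U|^p+d^{p+1}.$$
Now use (23) and $W_p(\mu_n,\tilde\mu_n)\le r$. The complement of $\Omega$ is negligible, since $W_p(\mu_n,\nu)\le1+\|X\|_{\rm HS}$. ∎

## 6. Proof of Theorem 2

Put $\pi_n=n\,\mathbb P(|\xi|\ge10\sqrt n)\le1$. We show that large entries create a gap in Jensen's inequality for the determinant.

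Fix $|z|\le1/2$ such that $\log|\det(X-z)|$ is integrable; this holds for almost every $z$. Let $y_1,\dots,y_n$ be the columns of $X-z$, and put
$$Z_k=\mathbb E\big[|\det(X-z)|^2\mid y_1,\dots,y_k\big],\qquad T_k=Z_k/Z_{k-1}.$$
Since $\mathbb ET_k=1$,
$$\mathbb E\log T_k=-\mathbb E[T_k-1-\log T_k]\le-(1-\log2)\,\mathbb P(T_k\ge2).\tag{24}$$

Let $k\le n/4$, and condition on $y_1,\dots,y_{k-1}$. For $S\subset\{k+1,\dots,n\}$, let $\Omega_S=y_1\wedge\dots\wedge y_{k-1}\wedge\bigwedge_{j\in S}e_j$. Let $\Pi_S$ be the projection onto the orthogonal complement of these vectors.

Expand each later column into its random part and $-ze_j$. The resulting terms are orthogonal. A column $x$ of $X$ and a fixed wedge $\Omega$ of $i$ vectors satisfy $\mathbb E\|\Omega\wedge x\|^2=\frac{n-i}n\|\Omega\|^2$. Hence
$$Z_k=\sum_Sb_S\|\Pi_Sy_k\|^2,\qquad b_S=|z|^{2|S|}\frac{(n-k-|S|)!}{n^{n-k-|S|}}\|\Omega_S\|^2.$$
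Since $\|\Omega_{S\cup\{j\}}\|\le\|\Omega_S\|$,
$$(s+1)\sum_{|S|=s+1}b_S\le n|z|^2\sum_{|S|=s}b_S.$$
So the $b_S$-weighted mean of $|S|$ is at most $n/4$. The weighted mean $\Pi$ of the $\Pi_S$ therefore satisfies $0\le\Pi\le I$ and $\operatorname{tr}\Pi\ge n/2$. In particular, at least $n/4$ of its diagonal entries are at least $1/4$. Moreover,
$$T_k=\frac{\|\Pi^{1/2}y_k\|^2}{\operatorname{tr}\Pi/n+|z|^2\Pi_{kk}}\ge\tfrac12\|\Pi^{1/2}y_k\|^2.$$
Let $x,x'$ be independent copies of a column of $X$. Symmetrization and Lévy's inequality give
$$\mathbb P(T_k\ge2)\ge\tfrac12\mathbb P\big(\|\Pi^{1/2}(x-x')\|\ge4\big)\ge\tfrac14\mathbb P\Big(\max_{j:\,\Pi_{jj}\ge1/4}|x_j-x_j'|\ge8\Big)\ge c\pi_n.$$
Sum (24) over all $k$ and use (22). For almost every $|z|\le1/2$,
$$\mathbb EU(z)\le\frac{\log(3n)}n-c\pi_n.$$
The average of $U$ over $B(0,1/2)$ equals $\int f\,d(\mu_n-\nu)$, where $f(w)$ is the average of $2\log|z-w|$ over that disc. This function is $4$-Lipschitz. Therefore
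$$4\,\mathbb EW_1(\mu_n,\nu)\ge c\pi_n-\frac{\log(3n)}n.$$
Combining this with the deterministic bound $W_1\ge2/(3\sqrt{3n})$ of [MM] proves the theorem. ∎
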